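# Boundary lattices and rigidity of homology planes of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns smooth complex surfaces of log general type with the homology of a point. For rational coefficients we prove the Finiteness Conjecture: only finitely many core graphs occur at infinity. For integral coefficients we prove that these surfaces have no moduli and form finitely many discrete series, all defined over one number field. Flat twists of the canonical bundle show that all but finitely many of them are also infinitesimally rigid.

**Contents**

1. Introduction
2. Preliminaries
3. Log canonical models associated to homology planes
4. Series of homology planes
5. Proof of the main theorem

## 1 Introduction

A homology plane is a smooth complex algebraic surface $S$ with the integral homology of a point. With rational coefficients one speaks of a $\mathbb Q$-homology plane. The first homology plane other than $\mathbb C^2$ was Ramanujam's contractible surface [R]. Those of log Kodaira dimension at most one are well understood, whereas for log general type there are many examples but no structure theorem. Tom Dieck and Petrie [tDP] constructed infinite series by cutting the cycles of a fixed configuration of rational curves, and expected finitely many discrete series, coming from lines and conics, to exhaust all cases. Flenner and Zaidenberg conjectured that these surfaces are rigid and unobstructed, and checked it on the known examples [FZ, Z]. The Finiteness Conjecture [Pe, Conjecture 1.1(c)] asserts that the dual graph at infinity has finitely many shapes once its twigs are collapsed. Tono bounded the number of twigs [T], which settled Zaidenberg's original, weaker version, and Palka proved the conjecture for complements of rational cuspidal curves [Pa]. The closest work is that of Pełka [Pe], who obtains all these statements under the hypothesis $\kappa(K_X+\frac12D)=-\infty$ on a completion $(X,D)$ of $S$.

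No such hypothesis is made here. We prove the Finiteness Conjecture for all $\mathbb Q$-homology planes of log general type (Theorem 3.3). We prove that homology planes of log general type, in particular the contractible ones, have no non-trivial deformation (Theorem 4.3), and that they form finitely many discrete series (Corollary 4.4). The setting resembles that of Dloussky's study of surfaces with global spherical shells [Dl]. There the curves span a sublattice of finite index in a unimodular lattice. Consequently their discriminant is the square of a polynomial in the blow-up data, and they carry a multiple of the canonical bundle up to a flat twist. The curves at infinity of a homology plane have the same property with index one, so they carry the divisor of a global 2-form. We follow this form through a degeneration. Together with the equality $e(S)=1$, it prevents the surface from degenerating at all. Its flat twists then give infinitesimal rigidity with at most finitely many exceptions. Our bounds are not effective, and we prove neither unobstructedness nor that lines and conics suffice.

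## 2 Preliminaries

### 2.1 Basic results on log surfaces

Boundaries of pairs are reduced divisors, and $e$ is the topological Euler number. A **log smooth family** is a smooth projective family of surfaces over a smooth irreducible variety, with a relative simple normal crossing (snc) divisor. After an étale base change we always suppose that all its strata have irreducible fibres. A **corner** is a germ of toric surface at its fixed point, with its two boundary branches.

**Proposition 2.1** ([KM, §4.1], [K1, §3.3]). *Let $(Y,B)$ be a log canonical surface and $y\in B$. Then $Y$ has a quotient singularity at $y$, and the total transform of $B$ on the minimal resolution has normal crossings. Either $B$ is smooth at $y$, or $B$ has a node and the germ is a corner. If $K_Y+B$ is Cartier and $B$ is smooth at $y$, then $Y$ is smooth at $y$.*

**Theorem 2.2** (logarithmic Bogomolov–Miyaoka–Yau inequality, see [L]). *If $(Y,B)$ is a projective log canonical surface with $K_Y+B$ ample, then $(K_Y+B)^2\le 3e(Y\setminus B)$.*

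**Theorem 2.3** ([HMX1, Theorem 3.1], [HMX2, Theorem 1.3]). *For each $v>0$ there are finitely many log smooth families with the following property. Let $(Y,B)$ be a projective log canonical surface with $K_Y+B$ ample and $(K_Y+B)^2\le v$. Then there are a fibre $(Z,\Delta)$ and a birational map $Z\dashrightarrow Y$ such that $\Delta$ contains the strict transform of $B$ and all contracted curves.*

### 2.2 Stable families

Let $T$ be a smooth curve and $\mathcal Y$ a normal threefold. A flat morphism $g:(\mathcal Y,\mathcal B)\to T$ is **locally stable** if $(\mathcal Y,\mathcal B+Y_t)$ is log canonical for every $t$. This property passes to finite covers which are étale in codimension one. The family is **stable** if moreover $g$ is projective and $K_{\mathcal Y/T}+\mathcal B$ is $g$-ample.

**Theorem 2.4.**

1) ([HMX3]) *If one fibre of a log smooth family over a curve is of log general type, then all are, and their log canonical models form a stable family.*

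2) ([K2, Chapter 2]) *After a finite base change, a stable family extends over the smooth completion of its base.*

3) ([A2], [K2, Chapter 2]) *The fibres $(Y_t,B_t)$ of a locally stable family are semi-log canonical. In particular $Y_t$ is reduced, $S_2$, and nodal in codimension one. The fibres of $\mathcal B\to T$ are reduced.*

4) ([KP], [PX]) *If a stable family over a projective curve satisfies $(K_{\mathcal Y/T}+\mathcal B)^3=0$, then all its fibres are isomorphic.*

### 2.3 The lattice of the boundary

Let $(X,D)$ be an snc completion of a smooth surface $S$, and $D_i$ the components of $D$.

**Proposition 2.5** ([F], [GPS]). *$S$ is a $\mathbb Q$-homology plane if and only if $X$ is rational, $D$ is a tree of rational curves, and the $D_i$ form a basis of $H_2(X,\mathbb Q)$. In this case $S$ is affine and $\sum\mathbb ZD_i$ has index $|H_1(S,\mathbb Z)|$ in $H_2(X,\mathbb Z)$, so that*
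$$|\det(D_i\cdot D_j)|=|H_1(S,\mathbb Z)|^2 .$$
*The homology planes are those of index one.*

For a homology plane there are therefore unique integers $a_i$ with
$$K_X+D\sim\sum a_iD_i . \tag{1}$$
Equivalently, $S$ carries a nowhere vanishing algebraic 2-form $\omega$.

**Theorem 2.6** ([MT]). *A $\mathbb Q$-homology plane of log general type contains no topologically contractible closed algebraic curve.*

A completion is **minimal** if no $(-1)$-curve of $D$ can be contracted without destroying the snc property. In log general type it is unique [Pe, §2.2]. A **tip** of $D$ is a component of valency at most one. A **twig** is a chain of components of valency at most two which contains a tip. The **core graph** is the unweighted dual graph of the minimal boundary, with each maximal twig collapsed to a vertex.

### 2.4 Expansions

**Definition 2.7** ([tDP], [Pe]). Let $(X_0,D_0)$ be a projective snc pair and $x_1,\dots,x_k$, $k\ge0$, distinct nodes of $D_0$. For each $i$ choose coprime positive integers $u_i,w_i$. Blow up $x_i$, and then successive nodes above it, so that the last exceptional curve $A_i$ has multiplicities $u_i$ and $w_i$ in the pull-backs of the two branches at $x_i$. Let $X$ be the resulting surface, and $D$ the reduced total transform of $D_0$ with the $A_i$ omitted. We call $(X,D)$, and also $X\setminus D$, the **expansion** with centres $x_i$ and weights $(u_i,w_i)$. The expansions with given centres form a **series**.

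Each $A_i$ is a $(-1)$-curve meeting $D$ transversally in two points. An expansion with given weights can be performed simultaneously in all fibres of a log smooth family.

## 3 Log canonical models associated to homology planes

In this section $S=X\setminus D$ is a $\mathbb Q$-homology plane of log general type, and $\pi:(X,D)\to(Y,B)$ is the morphism onto the log canonical model.

### 3.1 The boundary of the model

**Lemma 3.1.** *1) $\pi$ maps $S$ isomorphically onto $Y\setminus B$, the curve $B$ is a tree of smooth rational curves, and $(K_Y+B)^2\le3$.*

*2) If $S$ is a homology plane, then $B$ is reducible.*

**Proof:** 1) The divisor $D$ is connected and supports an ample divisor, so $\pi(D)=B$. Suppose that a curve $A\not\subset D$ is contracted to a point $y$. As $A$ meets $D$, we have $y\in B$. By Proposition 2.1, $\pi^{-1}(B)$ has normal crossings and $\pi^{-1}(y)$ is a tree of smooth rational curves.

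If $A$ met $D$ only once, then $A\cap S\simeq\mathbb C$, against Theorem 2.6. So $A$ lies on a cycle of $\pi^{-1}(B)$. This cycle leaves $\pi^{-1}(y)$ through two branches of $B$. Hence $y$ is a corner and $A$ is a toric divisor over it, with coefficient $1$ in $\pi^*(K_Y+B)-K_X$. This contradicts $\pi^*(K_Y+B)\le K_X+D$.

Thus $S\simeq Y\setminus B$. The nodal curve $B$ is obtained from the tree $D$ by contracting subtrees. The inequality is Theorem 2.2.

2) If $B$ were irreducible, (1) would give $K_Y+B\sim aB$ with an integer $a\ge1$. Then $\omega$ would be holomorphic on the smooth locus of $Y$, hence on $X$ since the singularities are rational. But $X$ is rational. $\Box$

### 3.2 Finiteness of the core graphs

Take $(Z,\Delta)$ as in Theorem 2.3 with $v=3$. The next lemma is a form of the reduction to toroidal blow-ups used for volumes in [A1] and [HMX1].

**Lemma 3.2.** *The map $Z\dashrightarrow Y$ becomes a morphism after finitely many blow-ups of nodes of $\Delta$ and of its total transforms.*

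**Proof:** The property of $\Delta$ is preserved when we blow up a node and take the reduced total transform. It is thus enough to show that the map is regular at each point $z$ which is not a node.

Let $p:W\to Z$ and $q:W\to Y$ resolve the map, and write $q^*(K_Y+B)=K_W+\Theta$. All coefficients of $\Theta$ are at most $1$. They are non-negative on curves not contracted by $q$, and $p_*\Theta\le\Delta$. By the negativity lemma,
$$G=p^*(K_Z+p_*\Theta)-(K_W+\Theta)$$
is effective. Suppose that a curve $E\subset p^{-1}(z)$ is not contracted by $q$. Then $G\cdot E<0$, so $E$ occurs in $G$. Since $\Delta$ is smooth or empty at $z$, the coefficient of $E$ in $p^*(K_Z+\Delta)-K_W$ is at most $0$. Its coefficient in $\Theta$ is therefore negative, a contradiction. $\Box$

**Theorem 3.3.** *There are finitely many log smooth families such that every $\mathbb Q$-homology plane of log general type is an expansion of one of their fibres. In particular only finitely many core graphs occur.*

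**Proof:** Let $\psi:Z'\to Y$ be the morphism of Lemma 3.2, let $\Delta'$ be the total transform of $\Delta$, and put $D'=\psi^{-1}(B)\subset\Delta'$. The curve $D'$ is connected and not negative definite. Every curve contracted by $\psi$ lies in $\Delta'$, and it is either contained in $D'$ or disjoint from it.

The exceptional locus of $Z'\to Z$ is a disjoint union of chains. Let $R$ be one of them.

*First case: some component $A$ of $R$ is neither in $D'$ nor contracted by $\psi$.* Outside the two nodes of $\Delta'$ on $A$, the map $\psi$ is an isomorphism near $A$ and sends $A$ into $S$. If neither node is on $D'$, then $\psi(A)$ is a complete curve in $S$. If exactly one is, then $\psi(A)\cap S$ is homeomorphic to $\mathbb C$. Both are impossible, so the two neighbours of $A$ belong to $D'$. Now $D'$ is connected and not contained in $R$. Hence it contains all the other components of $R$, and the two curves attached to the ends of $R$. Up to blow-ups on the boundary, this is an expansion.

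*Second case: there is no such component.* Then either $R\subset D'$, or $\psi(R)$ is a point of $S$.

Blow down the chains of the second case, and let $D_Z\subset\Delta$ be the image of $D'$. We obtain an expansion $S'$ of $(Z,D_Z)$ and a proper birational morphism $S'\to S$. Its exceptional curves come from components of $\Delta$ disjoint from $D_Z$, and they contract to smooth points. Contracting them in $Z$ gives an snc pair $(X_0,D_0)$ of which $S$ is an expansion. In each family of Theorem 2.3 there are finitely many choices for $D_Z$ and for these components, and $(-1)$-curves can be contracted in families. This proves the first assertion.

The number $n$ of components of $D_0$ and the number $k$ of centres are therefore bounded. The new boundary components of an expansion lie in at most $2k$ twigs. So the boundary has at most $n$ components outside its twigs, and at most $n+2k$ tips. Neither number increases when a $(-1)$-curve of valency at most two is contracted. The core graph thus has a bounded number of vertices. $\Box$

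## 4 Series of homology planes

### 4.1 The polynomial of a series

Fix a series which contains a $\mathbb Q$-homology plane. By Proposition 2.5, $D_0$ has $b_2(X_0)+k$ components. To each component $C$ associate a column. It lists the coordinates of $C$ in a basis of $H_2(X_0,\mathbb Z)$, followed by the multiplicities of $A_1,\dots,A_k$ in the pull-back of $C$. Let $P(u,w)$ be the determinant of this square matrix. It is linear in each pair $(u_i,w_i)$. The following formula, essentially due to tom Dieck and Petrie [tDP], plays the role of the discriminant formula of [Dl].

**Lemma 4.1.** *Every member of the series satisfies $|\det(D_i\cdot D_j)|=P(u,w)^2$. It is a homology plane if and only if $P(u,w)=\pm1$.*

**Proof:** The lattice $H_2(X,\mathbb Z)$ is the direct sum of $H_2(X_0,\mathbb Z)$ and the lattice of exceptional curves. Modulo the exceptional curves lying in $D$, the other components of $D$ are given by the columns above, up to the sign of the last $k$ entries. So the determinant of the $D_i$ in an integral basis is $\pm P(u,w)$. The divisor $D$ is a rational tree for all weights, and Proposition 2.5 applies. $\Box$

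**Example 4.2.** For four general lines in $\mathbb P^2$, with centres $L_1\cap L_3$, $L_1\cap L_4$ and $L_2\cap L_4$, one finds
$$\pm P=w_1w_2u_3+w_1u_2w_3-u_1w_2u_3-w_1u_2u_3 .$$

### 4.2 Main results

**Theorem 4.3 (Main theorem).** *Let $(\mathcal X,\mathcal D)\to T$ be a log smooth family. If one of the surfaces $S_t=X_t\setminus D_t$ is a homology plane of log general type, then all the $S_t$ are isomorphic.*

The proof occupies Section 5.

**Corollary 4.4.** *There are finitely many series such that every homology plane of log general type belongs to one of them, with weights satisfying $P(u,w)=\pm1$. Moreover:*

*i) all these surfaces are defined over a single number field;*

*ii) there is a plane curve whose complement is isomorphic to an open subset of each of them;*

*iii) with at most finitely many exceptions, their minimal completions satisfy $H^1(X,T_X(-\log D))=0$.*

**Proof:** Choose one fibre in each family of Theorem 3.3. If $S$ is an expansion of another fibre, perform this expansion in the whole family. By Theorem 4.3, $S$ is isomorphic to the corresponding expansion of the chosen fibre.

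Each chosen pair is a fibre of a log smooth family defined over $\overline{\mathbb Q}$. By the same argument it can be replaced by a fibre over a $\overline{\mathbb Q}$-point. The finitely many pairs, with their components and nodes, are then defined over one number field, and so are their expansions. This is i).

The finitely many surfaces $X_0\setminus D_0$ are rational, so they share an open subset of $\mathbb P^2$. This is ii).

A series with $k=0$ has a single member, so iii) follows from Theorem 4.5 below. $\Box$

### 4.3 Twisted 1-forms and infinitesimal deformations

We compare the cohomology of $T_X(-\log D)$ with that of its determinant. For singularities, comparisons of this kind go back to Wahl [W]; see also [BPSS]. Here we can use a whole family of flat twists, as in [Dl].

**Theorem 4.5.** *Let $S$ be a homology plane of log general type which is an expansion with $k\ge1$. Then its minimal completion satisfies $H^1(X,T_X(-\log D))=0$.*

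**Proof:** One has $H^0(T_X(-\log D))=0$ and $\chi(T_X(-\log D))=h^0(2K_X+D)$ by [FZ, Lemma 1.3] and [Pa, 4.3(i)]. The dual of $H^2(T_X(-\log D))$ is
$$V=H^0(X,\Omega^1_X(\log D)\otimes K_X).$$
It is therefore enough to embed $V$ in $H^0(2K_X+D)$. Elements of $V$ pull back to sections of the same kind on every completion.

*a) The map.* Let $(X',D')$ be the expansion, which dominates $(X,D)$, and put $A=A_1$. As $\operatorname{Pic}S=0$, the curve $A\cap S\simeq\mathbb C^*$ has a reduced equation $f\in\mathcal O(S)$. Write the elements of $V$ as $\theta\otimes\omega$, and set
$$\nabla_s(\theta\otimes\omega)=\Big(d\theta+s\,\frac{df}f\wedge\theta\Big)\otimes\omega,\qquad s\in\mathbb C .$$
This comes from a connection on $K_{X'}$ with logarithmic poles on $D'+A$, so it takes values in $H^0(2K_{X'}+D'+A)$. The last divisor has degree $-1$ on $A$. Hence $\nabla_s$ maps $V$ into $H^0(2K_{X'}+D')\subset H^0(2K_X+D)$.

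*b) Its kernel.* Put $S_0=S\setminus A$. Then $e(S_0)=1$, and $H_1(S_0,\mathbb Z)=\mathbb Z$ is generated by a meridian of $A$. The Alexander module of $S_0$ is thus a torsion module. So we can choose $s\notin\mathbb Q$ for which the local system of $d+s\,df/f$ has no $H^1$.

Suppose $\nabla_s(\theta\otimes\omega)=0$. By the comparison theorem [De],
$$\theta=dh+s\,h\,df/f,\qquad h\in\mathcal O(S_0).$$
Assume $h\neq0$, and blow up points of the boundary until $f$ is a morphism to $\mathbb P^1$.

Let $E$ be $A$ or a boundary component. Suppose that $dh/h+s\,df/f$ vanishes along $E$ as a logarithmic form. Since $s\notin\mathbb Q$, both $h$ and $f$ have order $0$ along $E$, and the residues on $E$ then show that $f|_E$ is constant. Along every other $E$ the logarithmic order of $\theta$ equals the order of $h$, so $h\omega$ is regular there. Thus the poles of $h\omega$ lie on boundary curves contained in fibres over $\mathbb C^*$.

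*c) These curves contract to rational singularities.* For $c\in\mathbb C^*$ consider the fibre $F_c\subset S$ of $f$. Let $p$ run over the singular points of its reduction. Let $C_i$ be its components with these points removed, and $m_i$ their multiplicities. Let $Q$ run over the connected components of the intersection of the boundary with the complete fibre. Denote by $\Sigma_p$ and $\Sigma_Q$ the parts of a nearby affine fibre close to $p$ and $Q$. Additivity of the Euler number gives
$$1=e(S_0)=\sum_{c\in\mathbb C^*}\Big(\sum_i(1-m_i)e(C_i)+\sum_p\big(1-e(\Sigma_p)\big)-\sum_Qe(\Sigma_Q)\Big).$$
Here $e(\Sigma_p)\le0$, and $e(C_i)\le0$ by Theorem 2.6.

No $Q$ is a whole fibre, since the boundary contains the fibre at infinity and its components are independent. Each $Q$ meets a horizontal boundary curve, since the boundary is connected. The monodromy permutes the components of $\Sigma_Q$ transitively, so each of them has a boundary circle and a puncture. Hence $-e(\Sigma_Q)$ is at least twice the genus of $\Sigma_Q$. All terms of the sum are non-negative, and this genus must be zero.

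When $Q$ is a curve, contract it and take a semistable reduction of $f-c$ at the resulting point. The nearby fibre has genus zero, so the exceptional curves of the reduced nodal fibre form rational trees. The first higher direct image of the structure sheaf of that fibre vanishes. By Nakayama's lemma the same holds for the resolution. The contracted point is therefore a finite quotient of a rational singularity, and is rational.

It follows that $h\omega$ is holomorphic on a projective rational surface, which is absurd. So $\nabla_s$ is injective. $\Box$

## 5 Proof of the main theorem

Two points of the base lie on an irreducible curve, so we may assume that the base is a smooth curve. A log smooth family is topologically locally trivial. Together with Theorem 2.4, this shows that every $S_t$ is a homology plane of log general type. After a base change, their log canonical models extend to a stable family
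$$g:(\mathcal Y,\mathcal B)\to T$$
over a smooth projective curve. Put $\mathcal P=K_{\mathcal Y/T}+\mathcal B$. By Theorem 2.4 4) and Lemma 3.1, we have to prove that $\mathcal P^3=0$.

**Sketch of proof:** 1) The number $e(S_t)=1$ splits into non-negative contributions of a special fibre, much as for degenerations of $\mathbb P^2$ in [M]. Each component contributes at least $1$, so the fibre is irreducible and all local contributions vanish.

2) Relation (1) then extends to $\mathcal Y$. The form $\omega$ has no periods, which excludes degenerate cusps. The vanishing of $H_1(S_t,\mathbb F_2)$ excludes double curves. The family is then locally trivial.

3) Relation (1) reduces $\mathcal P^3$ to intersection numbers on $\mathcal B$, and these are zero.

We now give the details. Fix any point $0\in T$, with local parameter $t$ and fibre $(Y,B)$. Let $\Gamma$ be the non-normal locus of $Y$. It is empty or a curve, and it has no component in common with $B$.

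### 5.1 Milnor fibres of the limit

For $y\in Y$ take a small closed ball about $y$, and then $t\ne0$ small. Let $N$ be the intersection of $Y_t$ with the ball, and $\partial N$ its intersection with the sphere. Put
$$C=N\cap B_t,\qquad M=N\setminus C,\qquad L=\partial N\setminus C,\qquad \varepsilon(y)=e(N)-e(C).$$
Then $M$ is an oriented 4-manifold with boundary $L$, and duality gives
$$H_i(M,L)\simeq H^{4-i}(N,C). \tag{2}$$
The interiors of $N$ and $C$ are Stein of dimensions 2 and 1. Hence
$$H_0(M,L)=H_1(M,L)=0. \tag{3}$$

**Lemma 5.1.** *Let $y\in B\cup\Gamma$, and suppose that $\mathcal P$ is Cartier at $y$, with local generator $\alpha$. One of the following holds:*

*a) $Y$ and $B$ are smooth at $y\in B$;*

*b) $y\notin B$ is a normal crossing point or a pinch point;*

*c) $y\in B$, the germ is a chain of one or more corners whose two free branches form $B$, and $L\simeq(S^1)^2\times\mathbb R$;*

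*d) $y\notin B$, the germ is a cycle of corners, and $L$ is a torus bundle over the circle.*

*In case d), $M$ contains a torus on which $\alpha$ has non-zero integral.*

**Proof:** Since $Y$ is $S_2$, a punctured neighbourhood of $y$ is connected. So every germ of the normalization over $y$ meets the preimage of $B\cup\Gamma$. By Proposition 2.1 it is either a smooth germ with smooth boundary, or a corner. The residue of $\alpha$ on a boundary branch is regular in the first case and has a simple pole in the second.

The surface $Y$ is determined by the involution which glues the branches over $\Gamma$, and this involution changes the sign of the residue [K1, §5.1]. Hence only germs of the same kind are glued, and a branch of a corner is never glued to itself. Smooth germs give a) or b). Corners give a chain or a cycle.

The link of a corner minus its boundary is a torus times an interval. Along $\Gamma\setminus\{y\}$ the family has local equation $z_1z_2=t^m$. So $L$ is obtained by joining these pieces end to end.

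Finally, on a corner $\alpha$ is a unit times $dz_1\wedge dz_2/z_1z_2$ in orbifold coordinates. Its integral over a small torus $|z_1|=|z_2|=\delta$ is non-zero. This torus lies in the smooth locus of $g$, so it moves into $M$. $\Box$

**Lemma 5.2.** *For $y\in B\cup\Gamma$ one has $\varepsilon(y)\ge0$, with strict inequality at a pinch point outside $B$. If $y\in B$ and $\varepsilon(y)=0$, then $H_*(M,L;\mathbb Z)=0$.*

**Proof:** The index one cover of $\mathcal P$ at $y$ is locally stable, and it induces an unramified Galois cover of $(M,L)$. It multiplies $\varepsilon(y)$ by its degree. If the covering pair is acyclic, so is $(M,L)$, by the Cartan–Leray spectral sequence. We may thus assume that Lemma 5.1 applies.

a) Both $N$ and $C$ are contractible.

b) At a normal crossing point the family is $z_1z_2=t^mh(z_3,t)$ with $h(z_3,0)\not\equiv0$. Then $\varepsilon(y)$ is the number of zeros of $h(\cdot,t)$. It vanishes exactly when $h$ is a unit.

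At a pinch point the family is $z_1^2=h(z_2,z_3,t)$ with $h(z_2,z_3,0)=z_2^2z_3$. So $\varepsilon(y)=2-e(\Lambda)$, where $\Lambda$ is the smooth branch curve in a bidisc. The boundary of $\Lambda$ consists of one circle near $\{z_3=0\}$ and at most two circles near $\{z_2=0\}$. The latter have positive linking number with the first, which therefore cannot bound a component on its own. So at most one component of $\Lambda$ is a disc, and $\varepsilon(y)\ge1$.

c) By (3), $N$ is connected and $H_1(L)\to H_1(M)$ is onto. The map $H_1(M)\to H_1(N)$ is onto because $Y_t$ is normal. Now $L$ retracts onto the boundary of a tube around a circle of $\partial C$. Hence $H_1(C)\to H_1(N)$ is onto. The curve $C$ is connected, being a nearby fibre in a flat deformation of a reduced curve germ (Theorem 2.4 and [BG]). Therefore, over any field $\mathbb F$, the cohomology of $(N,C)$ is concentrated in degree two, and
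$$\varepsilon(y)=\dim H^2(N,C;\mathbb F).$$
Both assertions follow, the second by (2).

d) Here $M=N$, and $b_2(M)\ge1$ by Lemma 5.1. By (3), $H^1(M,\mathbb Q)$ embeds in $H^1(L,\mathbb Q)$. The latter has dimension at most 3, with equality only for the 3-torus. In that case the triple cup product is non-zero on $L$, whereas $H^3(M)=0$. So $b_1(M)\le2$ and $\varepsilon(y)\ge0$. $\Box$

### 5.2 The limit is irreducible and normal

**Lemma 5.3.** *$Y$ is irreducible. One has $\varepsilon=0$ on $B\cup\Gamma$ and $\varepsilon=1$ elsewhere.*

**Proof:** Let $U=Y\setminus(B\cup\Gamma)$. It is normal, and its connected components $U_j$ correspond to the irreducible components of $Y$. Theorem 2.2, applied to the normalization of $Y$ with the preimage of $B\cup\Gamma$ as boundary, gives $e(U_j)\ge1$.

For $y\in U$ we have $b_1(M)=0$ by [GS], so $\varepsilon(y)=1+b_2(M)$. At general points of $B\cup\Gamma$ we have $\varepsilon=0$. Additivity of the Euler number yields
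$$1=e(S_t)=\sum_je(U_j)+\sum_{y\in U}\big(\varepsilon(y)-1\big)+\sum_{y\in B\cup\Gamma}\varepsilon(y).$$
The sums are finite, and Lemma 5.2 shows that all their terms are non-negative. $\Box$

Let $\mathcal B_i$ be the components of $\mathcal B$. By (1), the divisor $\mathcal P-\sum a_i\mathcal B_i$ is linearly equivalent to an integral vertical divisor. All fibres are reduced and irreducible, so
$$\mathcal P\sim\sum a_i\mathcal B_i+g^*\lambda \tag{4}$$
for a divisor $\lambda$ on $T$.

**Lemma 5.4.** *$Y$ is normal and $Y\setminus B$ is smooth.*

**Proof:** By (4), over a neighbourhood of $0$ there is a relative 2-form $\omega$ which generates $K_{\mathcal Y/T}$ outside $\mathcal B$. In particular $Y\setminus B$ is Gorenstein.

At $y\in U$ we have a smoothing with $b_2(M)=0$. Since $2p_g\le b_2(M)$ [S], the point is rational. It is thus smooth or a rational double point, and the latter has $b_2(M)>0$. So $U$ is smooth.

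At $y\in\Gamma\setminus B$ we apply Lemma 5.1 with $\alpha=\omega$. Case d) would give a non-zero period of $\omega$ on $S_t$, although $H_2(S_t)=0$. Pinch points are excluded by Lemmas 5.2 and 5.3. Since $\varepsilon(y)=0$, the family has the equation $z_1z_2=t^m$ at every point of $\Gamma\setminus B$.

Extend by zero the constant sheaf $\mathbb F_2$ on $\mathcal Y\setminus\mathcal B$, and let $\mathcal H^q$ be its sheaves of nearby cycles on $Y$. Their stalks are $H^q(N,C;\mathbb F_2)$, and there is a spectral sequence
$$E_2^{p,q}=H^p(Y,\mathcal H^q)\Longrightarrow H_c^{p+q}(S_t,\mathbb F_2).$$
All stalks on $B$ vanish, by (2) and Lemmas 5.2 and 5.3. So $\mathcal H^0$ and $\mathcal H^1$ are the extensions by zero of $\mathbb F_2$ from $Y\setminus B$ and from $\Gamma\setminus B$, and $\mathcal H^q=0$ for $q\ge2$.

As $Y$ is irreducible, $E_2^{4,0}=\mathbb F_2$. This is the only term of total degree 4, and $H^4_c(S_t,\mathbb F_2)\ne0$. Hence $d_2:E_2^{2,1}\to E_2^{4,0}$ is zero. It follows that $E_2^{2,1}=H_c^2(\Gamma\setminus B,\mathbb F_2)$ is a quotient of
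$$H^3_c(S_t,\mathbb F_2)\simeq H_1(S_t,\mathbb F_2)=0 .$$
Therefore $\Gamma$ is empty. $\Box$

### 5.3 Local triviality along the boundary

**Lemma 5.5.** *Near each $y\in Y$, the family $(\mathcal Y,\mathcal B)$ is analytically the product of the germ $(Y,B,y)$ with a disc.*

**Proof:** By Lemma 5.4 we may suppose $y\in B$. It suffices to find a finite cover of the germ, étale in codimension one, which is smooth over $T$ and has relative normal crossing boundary. Indeed, such a cover is Galois, because a smooth germ minus a subset of codimension two is simply connected. The finite group can then be linearized over $T$ in coordinates adapted to the boundary.

Pass first to the index one cover of $\mathcal P$. It is étale over $Y\setminus\{y\}$ and its special fibre is $S_2$, hence normal. We keep the same notation, and we still have $\varepsilon(y)=0$. In case a) of Lemma 5.1 we are done. Otherwise $(Y,B,y)$ is a single corner, and $\partial N$ is a lens space.

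The surjection $H_1(L)\to H_1(N)$ factors through $H_1(\partial N)$, so $b_1(N)=0$. As $(N,C)$ is acyclic, $b_1(C)=0$. The node of $B$ is therefore not smoothed, and $\mathcal B$ consists of two smooth branches meeting along a section $\sigma$. By Proposition 2.1, $g$ is smooth outside $\sigma$.

By Lemma 5.2, $H_1(L,\mathbb Z)\simeq H_1(M,\mathbb Z)$. Dividing by the meridians of the two branches gives
$$H_1(\partial N,\mathbb Z)\simeq H_1(N\setminus\sigma,\mathbb Z).$$
Let $\mathcal N$ be the part of the ball lying over a small disc of $T$. The Wang sequence shows that the inclusion of $\partial N\times(\text{punctured disc})$ in $\mathcal N\setminus(\sigma\cup Y)$ is an isomorphism on $H_1$. Dividing by the meridian of $Y$, we get
$$H_1(\partial N,\mathbb Z)\simeq H_1(\mathcal N\setminus\sigma,\mathbb Z).$$

The universal cover of $Y\setminus\{y\}$, which is cyclic, thus extends to a cover of $\mathcal N\setminus\sigma$. It extends further to a finite normal cover of $\mathcal N$, étale in codimension one. This cover is locally stable, so its special fibre is $S_2$. That fibre is therefore the germ of $\mathbb C^2$ with its two axes, and we have the required cover. $\Box$

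### 5.4 Computation of $\mathcal P^3$

Lemma 5.5 holds over every point of $T$. So each $\mathcal B_i$ is $\mathbb Q$-Cartier and, by Lemma 3.1, is a $\mathbb P^1$-bundle over $T$. Moreover the different on $\mathcal B_i$ is supported on a curve which is étale over $T$. After an étale base change, adjunction reads
$$\mathcal P|_{\mathcal B_i}=K_{\mathcal B_i/T}+\sum_lc_l\sigma_l,\qquad 0<c_l\le1,$$
with pairwise disjoint sections $\sigma_l$.

This divisor has positive degree on the fibres, so there are at least three sections. A $\mathbb P^1$-bundle with three disjoint sections is trivial, and since $T$ is complete, every section disjoint from them is constant. Hence
$$\sigma_l^2=0\ \text{ on }\mathcal B_i,\qquad \mathcal P\cdot\sigma_l=0,\qquad \mathcal P^2\cdot\mathcal B_i=0 .$$

By Lemma 3.1 2), two components, say $\mathcal B_1$ and $\mathcal B_2$, meet along one of these sections $\sigma$. The restriction of $\mathcal B_1$ to $\mathcal B_2$ is a multiple of $\sigma$, so $\mathcal B_1\cdot\sigma=0$. In the same way $\mathcal B_2\cdot\sigma=0$. The other components do not meet $\sigma$. Intersecting (4) with $\sigma$ gives $\deg\lambda=0$. Intersecting it with $\mathcal P^2$ then gives
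$$\mathcal P^3=\sum a_i\,\mathcal P^2\cdot\mathcal B_i=0 .$$
This proves Theorem 4.3. $\Box$
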